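# Continuity of the transition and rigorous wrapping-probability bounds for models in the three-dimensional U(1) universality class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a rigorous analysis of the XY and Villain models on the simple-cubic lattice in the directed flow representation. We prove that the magnetic transition is continuous: the spontaneous magnetization vanishes at the transition point, and there is no latent heat. We also prove that the wrapping probability on a torus of side $L\ge4$ obeys $\frac1{26}e^{-L/\xi}\le R_x\le72L^8e^{-(L-3)/\xi}$ at every temperature, where $\xi$ is the bulk correlation length. Wrapping probabilities therefore give one-sided bounds that converge to the point where $\xi$ diverges, with no scaling ansatz, and their shift exponent equals $1/\nu$ whenever either exponent exists. Throughout the magnetized phase, $R_x\to1$ and the superfluid stiffness is positive.

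## I. Introduction

The superfluid transition of $^4$He and the commensurate superfluid–insulator transition of planar lattice bosons are governed by three-dimensional (3D) U(1) criticality. The XY and Villain models are its standard lattice representatives.

Xu, Sun, Lv and Deng [1] located their critical points from the probability $R_x$ that the directed flow wraps around a torus. They found $T_c=2.201\,844\,1(5)$ for the XY model and $T_c=0.333\,067\,04(7)$ for the Villain model, with critical values $R_x=0.378\,7(2)$ and $\rho_sL=0.515\,6(3)$. Their exponents have since been refined (Table I).

**Table I.** Monte Carlo (MC) and conformal bootstrap (CB) estimates.

| Ref. | Method | Year | $\nu$ | $\eta$ |
|---|---|---|---|---|
| [1] | MC | 2019 | 0.671 83(18) | 0.038 53(48) |
| [2] | MC | 2019 | 0.671 69(7) | 0.038 10(8) |
| [3] | CB | 2020 | 0.671 75(10) | 0.038 176(44) |
| [4] | MC | 2025 | 0.671 72(2) | 0.038 16(2) |

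The analysis of Ref. [1] assumes that the transition is continuous, that $R_x$ stays positive at criticality, and that its finite-size shift is controlled by the bulk exponent $\nu$. To our knowledge, none of these statements has been proved.

Order at low temperature is known [5,6], and continuity is a theorem for the Ising model [7]. For the XY model, continuity was listed in 2026 as open in every dimension $d\ge3$ [8]. It does not follow from symmetry, since some nearest-neighbor U(1) ferromagnets have first-order transitions [9].

In this work we prove the three statements. Let $K$ be the coupling and $M(K)$ the spontaneous magnetization, and set
$$K_c=\sup\{K:\xi<\infty\},\qquad K_m=\inf\{K:M>0\}.$$
The following results hold for both models.

**Theorem 1.** $M(K_m)=0$, and $M(K)\to0$ as $K\downarrow K_m$. Moreover, let $K\le K_m$. The torus average of any continuous, local, rotation-invariant observable has the same limit along all sequences $L_j\to\infty$, $K_j\to K$. In particular, there is no latent heat.

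**Theorem 2.** For all $K>0$ and $L\ge4$,
$$\tfrac1{26}e^{-L/\xi}\le R_x\le72L^8e^{-(L-3)/\xi},\qquad \rho_sL\ge\tfrac1{13}e^{-L/\xi}.\tag{1}$$
For $K\ge K_c$ one has $\xi=\infty$, so $R_x\ge1/26$ and $\rho_sL\ge1/13$ for every $L\ge4$.

**Corollary.** Let $K_L=\sup\{K:R_x(L,K)\le1/30\}$. Then $K_L<K_c$ and $K_L\to K_c$. Furthermore, $K_c-K_L=L^{-1/\nu+o(1)}$ if and only if $\xi=(K_c-K)^{-\nu+o(1)}$ as $K\uparrow K_c$.

**Theorem 3.** For every $K>K_m$, $\lim_LR_x=1$ and $\liminf_L\rho_s>0$.

These results add no digits to the numerical estimates. We obtain $K_c\le K_m$, but the expected equality remains open. The Bose-Hubbard model of Ref. [1] is not treated.

Several ingredients come from earlier work. For the XY model, our loop representation and Lemma 2 are variants of those of van Engelenburg and Lis [10]. Pairing a wired copy with a free copy and invoking the infrared bound follows Ref. [7]. That proof relies on uniqueness of an infinite cluster, which we replace by a new argument on the drift of infinite strands. Our random reversal of strands is related to Sheffield's cluster swapping [11].

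The doubling iteration is modeled on OpenAI's Haldane-gap argument, reviewed and extended in Ref. [12]. A doubling bound on winding probabilities for the transverse-field Ising model appears in Ref. [13]. We also use the Tomboulis–Yaffe argument [14] and a commutator estimate in the spirit of Ref. [15].

Section II defines the models, and Sec. III develops the tools. Section IV proves the results, and Sec. V summarizes them.

## II. Models

Each site carries an angle $\theta_x$. Each edge $e$, oriented in a positive coordinate direction, carries a weight $B(\nabla_e\theta)>0$, where
$$B(\theta)=\sum_{n\in\mathbb Z}w_ne^{in\theta},\qquad w_n=I_n(K)\ \ \text{(XY)},\qquad w_n=e^{-n^2/2K}\ \ \text{(Villain)}.$$
In the flow conventions of Ref. [1], $K=1/T$ for the XY model and $K=T$ for the Villain model. Integrating out the angles gives $Z=\sum_n\prod_ew_{n_e}$, where the sum runs over conserved integer flows.

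We use periodic, free and wired boundary conditions. In a wired box, the outside spins are fixed at $0$ and flow may leave through the boundary edges. The free box is obtained by forcing these boundary flows to vanish.

For a finite edge set $F$,
$$\mathbb E\,e^{i\varphi\cdot n_F}=\Big\langle\prod_{e\in F}\frac{B(\nabla_e\theta+\varphi_e)}{B(\nabla_e\theta)}\Big\rangle>0,\tag{2}$$
$$\langle\cos(\mathbf m\cdot\theta)\rangle=\mathbb E\prod_{e\in F}\frac{w_{n_e+\gamma_e}}{w_{n_e}},\tag{3}$$
$$\mathbb P(n_F=k)\le\prod_{e\in F}\frac{w_{k_e}}{w_0}.\tag{4}$$
Here $\gamma$ is any integer flow on $F$ with divergence $\mathbf m$. Equations (2) and (3) follow from the Fourier expansion. Inequality (4) holds because $B>0$, so inserting sources cannot increase a partition function.

We use three standard facts.

- **(G)** Ginibre's inequality [16]: $\langle\cos(\mathbf m\cdot\theta)\rangle$ does not decrease when edges are added, $K$ is raised, or spins are fixed at $0$. The edge arguments may be arbitrary integer combinations of angles.
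- **(S)** The two-point function $\langle\cos(\theta_x-\theta_y)\rangle$ satisfies $G(x,z)\ge G(x,y)G(y,z)$ [10].
- **(LR)** The Lieb–Rivasseau inequality [17]: if a box $\Lambda$ contains $x$ but not $y$, then $G(x,y)\le\sum_{z\in\partial\Lambda}G^{\rm free}_\Lambda(x,z)G(z,y)$, where $\partial\Lambda$ is the inner boundary.

These facts extend from the XY model to the Villain model, because a Villain edge is the limit of a chain of $N$ XY edges with coupling $NK$ [18].

By (G), the free and wired states have translation-invariant infinite-volume limits. By (2) and (4) their flow laws also converge, and (2)–(4) persist in the limit. From now on $G(x)$ is the infinite-volume free two-point function, and
$$M=\langle\cos\theta_0\rangle^{\rm wired},\qquad \frac1\xi=-\lim_{r\to\infty}\frac{\ln G(re_1)}r,\qquad \Gamma=\inf_A\frac1{|A|^2}\sum_{x,y\in A}G(x-y).$$
The infimum is over nonempty finite sets. Fact (S) and lattice symmetry give $G(x)^2\le G(2x_1e_1)\le e^{-2|x_1|/\xi}$, so
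$$G(x)\le e^{-|x|_\infty/\xi}.\tag{5}$$

## III. Methodology

### A. Two-copy loop representation

For two flows $n,n'$, put $S=n+n'$ and $D=n-n'$.

**Lemma 1.** There are coefficients $c(k,S)\ge0$, vanishing unless $k\equiv S\pmod 2$, such that
$$w_nw_{n'}=\sum_{k\ge0}c(k,S)\binom{k}{(k+D)/2}.\tag{6}$$
They satisfy $\sum_{k,S}k2^kc(k,S)<\infty$, and $c(k,S)>0$ implies $c(k+2,S)>0$.

*Proof.* Let $\zeta=2\cos\psi$. The binomial in (6) is the coefficient of $e^{iD\psi}$ in $\zeta^k$.

For the XY model, $\sum w_nw_{n'}e^{iS\varphi+iD\psi}=e^{K\zeta\cos\varphi}$. Hence
$$c(k,S)=\frac{(K/2)^k}{\left(\frac{k+S}2\right)!\left(\frac{k-S}2\right)!}\qquad(|S|\le k).$$

For the Villain model, $w_nw_{n'}=q^{S^2/4}q^{D^2/4}$ with $q=e^{-1/K}$. Jacobi's triple product gives
$$\sum_{D\ \rm even}q^{D^2/4}e^{iD\psi}=\prod_{j\ge1}(1-q^{2j})\big[(1-q^{2j-1})^2+q^{2j-1}\zeta^2\big],$$
$$\sum_{D\ \rm odd}q^{D^2/4}e^{iD\psi}=q^{1/4}\zeta\prod_{j\ge1}(1-q^{2j})\big[(1-q^{2j})^2+q^{2j}\zeta^2\big].$$
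Both are entire in $\zeta$, and all their coefficients of the appropriate parity are positive. ∎

A *loop configuration* $\omega$ consists of

- a conserved flow $S$;
- $k_e$ labeled, oriented *links* on each edge $e$;
- at each site $x$, a bijection from the $d_x$ incoming links to the $d_x$ outgoing links.

Its weight is
$$\prod_ec(k_e,S_e)\prod_x\frac1{d_x!}.\tag{7}$$
Let $D_e$ be the net orientation of the links on $e$. Summing over bijections cancels the factorials. By (6), the flows $(S\pm D)/2$ are then two independent copies of the model.

The bijections join links into *strands*. These are closed loops or, in a wired box, paths with both ends outside the box. Reversing a strand at fixed $S$ preserves (7).

**Lemma 2.** Take two periodic copies, or one wired and one free copy, with two-point functions $G_1,G_2$. Then
$$\mathbb P(\text{some strand visits both }x\text{ and }y)\le2G_1(x,y)G_2(x,y).$$

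*Proof.* Assume $x\ne y$ and sum out the bijections at $x$ and $y$. This cuts the strands into segments. Let $j$ of them run from $x$ to $y$, and $j'$ from $y$ to $x$.

Reversing one of the $j$ segments preserves the weight, $S$ and the boundary flows. It creates unit sources at $x$ and $y$ in $n$, and opposite sources in $n'$. Each resulting configuration has exactly $j'+1$ preimages. Therefore $\mathbb E[j/(j'+1)]\le G_1G_2$, and likewise $\mathbb E[j'/(j+1)]\le G_1G_2$. The two ratios sum to at least $1$ whenever $j+j'\ge1$. ∎

### B. Winding quantities

On a torus, let $\mathcal W_i$ be the net flow through a plane perpendicular to direction $i$. For the cubic torus, $R_x=\mathbb P(\mathcal W_1\ne0)$ and $\rho_sL=\mathbb E\,\mathcal W_1^2$, as in Ref. [1]. We write $G_L$ for its two-point function and $M_L^2=\langle|L^{-3}\sum_xe^{i\theta_x}|^2\rangle$.

We also introduce
$$a_i=1-\mathbb E\cos(\pi\mathcal W_i/2).$$
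By (2), $a_i<1$. On the cubic torus the $a_i$ share a value $a(L)$, and
$$\mathbb P(\mathcal W_1\text{ odd})\le a(L)\le\min(2R_x,\rho_sL).\tag{8}$$

The transfer matrix in direction 1 is $\mathcal T=V^{1/2}PV^{1/2}$. Here $V$ multiplies by the in-plane weights, and $P$ convolves every angle with $B$. Since $w_n>0$, $\mathcal T$ is positive and trace class. It commutes with the projections $\Pi_n$ onto total angular momentum $n$. With $\varrho=\mathcal T^{L_1}/Z$, we have $\mathbb P(\mathcal W_1=n)=\operatorname{Tr}\varrho\Pi_n$.

### C. Finite-size inequalities

**Lemma 3.** Double side $i$ of a rectangular torus, and mark quantities on the doubled torus by a hat. Then
$$\hat a_i\le\frac{a_i^2}{2(1-a_i)^2},\qquad \hat a_j\le\frac{1-(1-a_j)^2}{(1-a_i)^2}\quad(j\ne i).\tag{9}$$

*Proof.* A flow on the doubled torus is a pair $(n,n')$ on the original torus, with the two sheets exchanged across a seam perpendicular to direction $i$. The sum $S$ is conserved. So is $D$, provided each seam edge is counted with the opposite sign at its head.

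Apply (6), and fix $S$, the links and their unoriented pairings. For two independent copies, each loop has two admissible orientations. For the doubled torus, the orientation must flip at each seam crossing. A loop then has two admissible orientations if its winding in direction $i$ is even, and none otherwise.

Let $E$ be the two-copy event that all loops have even winding in direction $i$. We have shown that, for bounded $\Phi$,
$$\hat Z\,\hat{\mathbb E}[\Phi(S)]=Z^2\,\mathbb E[\Phi(S)\mathbf 1_E].\tag{10}$$

Given the unoriented loops, with windings $\pm b_\lambda$ in direction $i$, the orientations are independent and uniform. Thus
$$(1-a_i)^2=\mathbb E\,e^{i\pi(\mathcal W_i-\mathcal W_i')/2}=\mathbb E\prod_\lambda\cos\frac{\pi b_\lambda}2\le\mathbb P(E)=\frac{\hat Z}{Z^2}.\tag{11}$$

For $j\ne i$, $\hat{\mathcal W}_j$ is the flux of $S$. Dropping $\mathbf 1_E$ in (10) gives $(\hat Z/Z^2)\hat a_j\le1-(1-a_j)^2$.

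For direction $i$, let $p_r=\mathbb P(\mathcal W_i\equiv r\bmod4)$, so that $p_1=p_3$ and $a_i=2p_1+2p_2$. Apply $\operatorname{Tr}X^2\le(\operatorname{Tr}X)^2$, valid for $X\ge0$, in each of the four sectors. This gives
$$(\hat Z/Z^2)\,\hat a_i\le2p_1^2+2p_2^2\le a_i^2/2.$$
Both claims now follow from (11). ∎

We also need the infrared bound
$$\tilde G_L(p):=\sum_xG_L(x)e^{ip\cdot x}\le\frac{\kappa}{\max_j(1-\cos p_j)}\qquad(p\ne0).\tag{12}$$
For the XY model, $\kappa=1/K$ [5]. For the Villain model, $\kappa=e^{1/K}-1$; see Ref. [6] and the Appendix.

Let $O$ be the average of $e^{i\theta_x}$ over the plane $x_1=0$. Let $O_r$ be its average over an $r\times r$ square $A_r$ in that plane, and put $\chi_r(p)=r^{-2}\sum_{x\in A_r}e^{ip\cdot x}$. Since $|p|^{-2}$ is locally integrable in three dimensions,
$$\delta_r:=\int_{[-\pi,\pi]^3}\frac{d^3p}{(2\pi)^3}\frac{|\chi_r(p)|^2}{\max_j(1-\cos p_j)}\to0\qquad(r\to\infty).$$
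Fourier expansion, (12) and (G) give
$$r^{-4}\sum_{x,y\in A_r}G(x-y)\le\liminf_LM_L^2+\kappa\delta_r,\qquad \limsup_L\langle|O_r-O|^2\rangle\le\kappa\delta_r.\tag{13}$$

## IV. Rigorous Results and Finite-size Analyses

### A. Continuity of the transition

**Proposition.** If $\Gamma=0$, then the infinite-volume wired and free flows have the same law. The two states then agree on rotation-invariant local observables, and $M=0$.

*Proof.* We show that any difference between the two laws forces infinite strands to carry a nonzero drift, and that such a drift is impossible.

**Step 1. Random reversal.** Let $\mathbb P_N$ be the loop measure of two wired copies in $\Lambda_N=[-N,N]^3$. Let $\mu_N$ be $\mathbb P_N$ conditioned on $n'=0$ on the boundary edges. Under $\mu_N$, the copies are wired and free. Sources cannot increase the interior partition function, so the conditioning event has probability at least
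$$(w_0/B(0))^{\#\text{boundary edges}}\ge e^{-CN^2}.$$

Sample $\omega$ from $\mu_N$ and give each strand an independent fair sign $\epsilon$, inherited by its links. Reverse the strands with $\epsilon=-1$ to obtain $\tilde\omega$. This randomization preserves $\mathbb P_N$, so
$$\operatorname{law}(\tilde\omega)\le e^{CN^2}\,\mathbb P_N.\tag{14}$$

By (4) and (6), $\mu_N(k_e=k,S_e=s)\le2^kc(k,s)/w_0^2$. We may therefore shift $(\omega,\epsilon,\tilde\omega)$ by a uniform site of $\Lambda_N$ and take a subsequential local limit $\mathbb P$.

This limit is translation invariant, and $\mathbb Ek_e<\infty$. The signs are constant along strands, and $\tilde\omega$ is still obtained from $\omega$ by the prescribed reversals. The flows $n,n'$ of $\omega$ are independent, with the infinite-volume wired and free laws. Every strand is a finite loop or a bi-infinite path.

**Step 2. Local modifications.** A *pattern* in a box $\Delta$ specifies the data on all edges touching $\Delta$ and the bijections at its sites. Let $\alpha,\alpha'$ be admissible patterns that agree on the boundary edges of $\Delta$ and have positive weights $W(\alpha),W(\alpha')$ under (7). We claim that, for every event $H$ depending only on the remaining data of $\tilde\omega$,
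$$W(\alpha')\,\mathbb P(\tilde\omega_\Delta=\alpha,\,H)=W(\alpha)\,\mathbb P(\tilde\omega_\Delta=\alpha',\,H).\tag{15}$$

Consider the bounded variables
$$X_z=W(\alpha')\mathbf 1\{\text{pattern }\alpha\text{ in }\Delta+z\}-W(\alpha)\mathbf 1\{\text{pattern }\alpha'\text{ in }\Delta+z\}.$$
Split the translates inside $\Lambda_N$ into $|\Delta|$ classes of disjoint boxes. Under $\mathbb P_N$, condition on everything except the interior edges and the bijections of the boxes in one class. The corresponding $X_z$ are then independent and centered.

By Hoeffding's inequality, $\mathbb P_N(|\sum_zX_z|>tN^3)\le C'e^{-cN^3}$ for each $t>0$, with $c=c(t)>0$. By (14), the same event for $\tilde\omega$ has probability tending to zero. Hence $\mathbb EX_0(\tilde\omega)=0$, which is (15) without $H$. Applying this in larger boxes gives (15) for cylinder events, and therefore for all $H$.

**Step 3. Drift.** Fix a finite edge set $F$, an edge $e\in F$ and $s\in\mathbb Z^F$. For a link $\ell$ on a translate $e+z$, let
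$$f(\ell)=\pm\mathbf 1\{S_{F+z}=s\},$$
with the sign given by the orientation of $\ell$. Set $f=0$ on all other links.

Weight $\mathbb P$ by the counting measure on the links of the three edges leaving the origin. This gives a finite measure $\mathbb Q$ on configurations with a marked link. Passing to the next link on a strand is a bijection of the links that commutes with translations. By translation invariance, this move followed by recentering preserves $\mathbb Q$.

Birkhoff's theorem now shows that, almost surely, the forward and backward averages of $f$ along every strand exist and coincide. On an infinite strand, call the common value its *drift* $u$. Set $u=0$ on finite loops. The same statements hold for $\tilde\omega$, whose drifts are $\epsilon u$.

Finite loops contribute nothing to $\int f\,d\mathbb Q$. Indeed, reversing the closed loop through a given link preserves $\mu_N$ and changes the sign of $f$. For loops of bounded length this symmetry passes to the limit, and dominated convergence removes the length bound. Therefore
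$$\mathbb E\big[D_e\mathbf 1\{S_F=s\}\big]=\int f\,d\mathbb Q=\int u\,d\mathbb Q.\tag{16}$$

**Step 4. All infinite strands of $\tilde\omega$ have the same drift, almost surely.** Suppose not. By countability, there are a box $\Delta$, a pattern $\alpha$ and two links entering sites $x,y\in\Delta$ with the following property. With positive probability, $\tilde\omega_\Delta=\alpha$ and these links lie on infinite strands $\sigma,\sigma'$ with different drifts.

Choose a self-avoiding lattice path from $x$ to $y$ in $\Delta$. Add two oppositely oriented links to each of its edges, leaving $S$ unchanged. Route the past of $\sigma$ along the new forward links into the future of $\sigma'$. Route the past of $\sigma'$ along the new backward links into the future of $\sigma$. If $x=y$, simply exchange the two continuations.

The new pattern has positive weight by Lemma 1, and $f$ is unchanged on the old links. By (15), with positive probability $\tilde\omega$ contains a strand whose forward and backward averages differ. This contradicts Step 3.

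**Step 5. The drift vanishes.** Fix a labeled link $\ell$. Let $t_x=\operatorname{sgn}u(\ell+x)$ and $\epsilon_x=\epsilon(\ell+x)$, both taken to be zero if the link is absent. Step 4 gives
$$t_xt_y\epsilon_x\epsilon_y=|t_xt_y|.$$

In finite volume, the conditional mean of $\epsilon_x\epsilon_y$ given $\omega$ vanishes unless the two links share a strand. Lemma 2 and (G) therefore give
$$|\mathbb E[\Phi(\omega)\epsilon_x\epsilon_y]|\le2G(x-y)$$
for every local $\Phi$ with $|\Phi|\le1$. This bound passes to the limit, and then to all measurable $|\Phi|\le1$ by $L^1$ approximation.

Take $\Phi=t_xt_y$. For every nonempty finite $A$,
$$(\mathbb E|t_0|)^2\le\mathbb E\Big(\frac1{|A|}\sum_{x\in A}|t_x|\Big)^2\le\frac2{|A|^2}\sum_{x,y\in A}G(x-y).$$
Since $\Gamma=0$, we conclude that $u=0$ almost surely.

**Step 6. Identification of the laws.** Multiply (16) by $e^{i\varphi\cdot s}$ and sum over $s$. This gives
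$$\mathbb E\big[(n_e-n_e')e^{i\varphi\cdot(n_F+n_F')}\big]=0\qquad(e\in F).$$
The characteristic functions $\phi_1,\phi_2$ of $n_F,n'_F$ thus satisfy $\phi_2\nabla\phi_1=\phi_1\nabla\phi_2$. They are positive by (2) and equal $1$ at the origin, so they coincide.

By (3), the two states agree on $\cos(\mathbf m\cdot\theta)$ whenever $\sum_xm_x=0$. Sine averages vanish by symmetry, so the states agree on all rotation-invariant local observables. Finally,
$$M^2\le\Big\langle\Big||A|^{-1}\sum_{x\in A}e^{i\theta_x}\Big|^2\Big\rangle^{\rm wired}=|A|^{-2}\sum_{x,y\in A}G(x-y)$$
for every $A$. Hence $M^2\le\Gamma=0$. ∎

*Proof of Theorem 1.* Fix all spins outside two separated boxes of radius $r$. By (G),
$$G_L(x)\le\big(\langle\cos\theta_0\rangle^{\rm wired}_{\Lambda_r}\big)^2$$
whenever the torus distance satisfies $|x|_\infty>2r+1$. It follows that $\limsup_LM_L\le M$.

For $K<K_m$, (13) therefore gives $r^{-4}\sum_{x,y\in A_r}G(x-y)\le\kappa\delta_r$. As a supremum of finite-volume correlations, $G$ is lower semicontinuous in $K$, so the bound also holds at $K_m$. Thus $\Gamma=0$ for all $K\le K_m$, and the Proposition gives $M(K_m)=0$. As an infimum of finite-volume averages, $M$ is upper semicontinuous, so $M(K)\to0$ as $K\downarrow K_m$.

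For the last claim, (G) bounds the torus average of $\cos(\mathbf m\cdot\theta)$ at $(L_j,K_j)$ by its free and wired averages in a fixed box. Let $j\to\infty$, and then enlarge the box. For $\sum_xm_x=0$, the two bounds meet by the Proposition. Uniform approximation by trigonometric polynomials completes the proof. ∎

The same proof works on $\mathbb Z^d$ for every $d\ge3$. Since $\xi<\infty$ implies $\Gamma=0$, the Proposition also gives $K_c\le K_m$.

### B. Determining critical points

*Proof of Theorem 2.*

*Doubling.* Suppose $a=a(L)\le1/13$. Apply Lemma 3 in the three directions in turn.

1. After doubling direction 1, $a_1\le\frac12(13/12)^2a^2$ and $a_2=a_3\le(13/12)^2-1=25/144$.
2. Doubling direction 2 multiplies the bound on $a_1$ by at most $2(144/119)^2$. It leaves $a_3\le(144/119)^2-1=6575/14161$.
3. Doubling direction 3 multiplies the bound on $a_1$ by at most $2(14161/7586)^2$.

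The final torus is cubic, so
$$a(2L)\le2\Big(\frac{13}{12}\cdot\frac{144}{119}\cdot\frac{14161}{7586}\Big)^2a^2=2\Big(\frac{18564}{7586}\Big)^2a^2\le13a^2.$$
Iteration gives
$$13\,a(N)\le[13\,a(L)]^{N/L}\qquad(N=2^jL).\tag{17}$$

*Lower bounds.* Put $U=e^{i\theta_0}$ and $t=r/N\le1/2$. Then
$$G_N(re_1)=\operatorname{Tr}(\varrho^{1-t}U^*\varrho^tU).$$
The unitary $U$ exchanges the sectors of even and odd angular momentum. With $p=\mathbb P(\mathcal W_1\text{ odd})$, Hölder's inequality for traces and (8) give
$$G_N(re_1)\le p^t+p^{1-t}\le2\,a(N)^{r/N}.$$

Let $j\to\infty$ and use (G) and (17). We obtain $G(re_1)\le2[13a(L)]^{r/L}$ for every $r$, so $a(L)\ge e^{-L/\xi}/13$. This inequality is trivial when $a(L)>1/13$. Both lower bounds in (1) now follow from (8).

*Upper bound.* By (2), the characteristic function of $\mathcal W_1$ is positive, so $0$ is its most likely value. For two independent copies this gives $R_x\le\mathbb P(\mathcal W_1\ne\mathcal W_1')$.

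If the windings differ, some loop winds in direction 1. It visits both planes $x_1=0$ and $x_1=\lfloor L/2\rfloor$. For $x,y$ in these planes, apply (LR) with a box of radius $r=\lfloor L/2\rfloor-1$. Its boundary has at most $6L^2$ sites, so (5) gives $G_L(x-y)\le6L^2e^{-r/\xi}$. Summing Lemma 2 over the $L^4$ pairs yields
$$R_x\le72L^8e^{-2r/\xi}\le72L^8e^{-(L-3)/\xi}.$$

*The point $K_c$.* By (1), $\{K:\xi<\infty\}=\bigcup_L\{K:R_x(L,K)<1/26\}$. This set is open, and $\xi$ is nondecreasing in $K$. Hence $\xi=\infty$ exactly when $K\ge K_c$. ∎

In particular, a value $R_x<1/26$ at a single size certifies $K<K_c$. The only uncertainty in applying this test is that of evaluating $R_x$.

### C. Determining the critical exponent $\nu$

*Proof of the Corollary.* At fixed $L$, $R_x$ is continuous in $K$, tends to $0$ as $K\to0$, and is at least $1/26$ for $K\ge K_c$. Therefore $K_L<K_c$ and $R_x(L,K_L)=1/30$. For fixed $K<K_c$, (1) gives $R_x\to0$, so $K_L\to K_c$.

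Inserting $R_x=1/30$ into (1), and using $\ln(30/26)>1/7$, gives
$$\frac{L-3}{\ln(2160L^8)}\le\xi(K_L)\le7L.\tag{18}$$
Thus $\xi(K_L)=L^{1+o(1)}$, and the bulk power law implies the shift law.

Conversely, assume the shift law. For $K$ slightly below $K_c$, take the largest $L$ with $K_L\le K$. Then $K_L\le K<K_{L+1}$, so $K_c-K=L^{-1/\nu+o(1)}$. Monotonicity of $\xi$ and (18) give $\xi(K)=L^{1+o(1)}$, which is the bulk law. ∎

### D. The magnetized phase

*Proof of Theorem 3.* For $K>K_m$, the Proposition gives $\Gamma>0$. By (13), $\liminf_LM_L^2\ge\Gamma$.

The function $g(t)=\operatorname{Tr}(\mathcal T^{L-t}O^*\mathcal T^tO)/Z$ is a positive sum of exponentials, hence convex on $[0,L]$. By (12), $g(0)-g(1)\le\kappa/L^2$. In Hilbert–Schmidt norm, therefore,
$$\|[O,\varrho^{1/2}]\|^2=2[g(0)-g(L/2)]\le\kappa/L.$$

Put $b_n=\operatorname{Tr}(\varrho\Pi_n|O|^2)$. Then $b_n\le\mathbb P(\mathcal W_1=n)$, and $\sum_nb_n=\langle|O|^2\rangle\ge M_L^2$. Since $O\Pi_n=\Pi_{n+1}O$, the two terms of $[O,\varrho^{1/2}]\Pi_n$ have norms $\sqrt{b_n}$ and $\sqrt{b_{n+1}}$. Hence
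$$\sum_n\big(\sqrt{b_n}-\sqrt{b_{n+1}}\big)^2\le\kappa/L.\tag{19}$$
Summation by parts and the Cauchy–Schwarz inequality give
$$M_L^2\le\sum_n\big(n+\tfrac12\big)(b_n-b_{n+1})\le\Big[\frac\kappa L\,(4\rho_sL+1)\Big]^{1/2}.$$
Thus $\liminf_L\rho_s\ge\Gamma^2/(4\kappa)>0$.

It remains to treat $p_0=1-R_x$. Telescoping and (19) give $b_0\le2\sqrt{\kappa/L}$.

Inserting $\Pi_0$ amounts to integrating over a twist angle on a seam, which we place far from $A_r$. Fact (G) applies to this enlarged system. Comparison with free boxes gives
$$\operatorname{Tr}(\varrho\Pi_0|O_r|^2)\ge p_0\,[\Gamma-o(1)]\qquad(L\to\infty).$$
The left side is at most $2b_0+2\langle|O_r-O|^2\rangle$. By (13), $\Gamma\limsup_Lp_0\le2\kappa\delta_r$. Letting $r\to\infty$ gives $R_x\to1$. ∎

## V. Summary

We have proved that the magnetic transitions of the 3D XY and Villain models are continuous. Their wrapping probability decays at the exact rate $1/\xi$ for $K<K_c$, is at least $1/26$ for all $L\ge4$ when $K\ge K_c$, and tends to one for $K>K_m$. The thresholds $K_L$ are rigorous lower bounds converging to $K_c$, and they determine $\nu$ whenever it exists. The critical amplitudes measured in Ref. [1] satisfy our bounds. The equality $K_c=K_m$, the existence of $\nu$, and the convergence of $R_x(L,K_c)$ to a value below one remain open.

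## Appendix: Infrared bound for the Villain model

We follow Refs. [5,6], keeping the constant explicit for every $K$.

Let $A=L^{-1}\sum_xe^{ip_\perp\cdot x}e^{i\theta_x}$, summed over a plane, and let $h(t)=\langle\overline{A(0)}A(t)\rangle$. This function is symmetric under $t\to L-t$, and convex on $[0,L]$ by positivity of $\mathcal T$. Its periodic second differences $h''(t)$ sum to zero and are nonnegative for $t\ne0$. Hence
$$2(1-\cos p_1)\tilde G_L(p)=\sum_{t\ne0}h''(t)(1-\cos p_1t)\le4[h(0)-h(1)]=2\langle|A(0)-A(1)|^2\rangle.$$

Set
$$\tau=P^{1/2}V(PV)^{L-1}P^{1/2}/Z,\qquad X=P^{-1/2}AP^{1/2},\qquad Y=P^{-1/2}\bar AP^{1/2}.$$
In the Fourier basis, the diagonal of the density matrix $\tau$ is the law of the flows between two adjacent planes. Its entries have Gaussian decay, while those of $X$ and $Y$ grow at most exponentially, so all traces below converge absolutely.

Using $(X-Y^*)^*(X-Y^*)\ge0$, we find
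$$\langle|A(0)-A(1)|^2\rangle=\operatorname{Tr}\tau\,[YX+X^*Y^*-YY^*-XX^*]\le\operatorname{Tr}\tau\,[X^*,X].$$
Terms at different sites commute. Each of the $L^2$ sites contributes $L^{-2}$ times the mean of
$$\frac{w_n}{w_{n+1}}-\frac{w_{n-1}}{w_n}=(e^{1/K}-1)\frac{w_{n-1}}{w_n}.$$
By (3), this mean equals $(e^{1/K}-1)\langle\cos\nabla_e\theta\rangle\le e^{1/K}-1$. Permuting the axes gives (12).
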